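\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\title{Mazur's torsion theorem over $\Q_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that for a set of primes $p$ of positive density, every elliptic curve defined over the cyclotomic $\Z_p$-extension of $\Q$ has one of the fifteen torsion subgroups which occur over $\Q$.
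\end{abstract}

\section{Introduction}

This paper extends Mazur's torsion theorem to some fields of infinite degree:
\begin{theorem}\label{thm_main}
There is a set of primes $p$ of positive density with the following property. Let $\Q_\infty$ be the cyclotomic $\Z_p$-extension of $\Q$, and let $E$ be any elliptic curve over $\Q_\infty$. Then the torsion subgroup of $E(\Q_\infty)$ is one of the groups
\[ \Z/m\Z \quad (1\le m\le 10 \text{ or } m=12), \qquad \Z/2\Z\oplus\Z/2m\Z\quad (1\le m\le 4). \]
\end{theorem}
The curve $E$ is not assumed to come from $\Q$. The theorem therefore says that infinitely many modular curves, including $X_1(N)$ for every prime $N\geq 11$, have no non-cuspidal points in any layer of the tower.

Over $\Q$ the list is due to Mazur \cite{Maz77}. Merel \cite{Mer96} bounded torsion over number fields of each degree, but such a bound must grow with the degree. Torsion over $\Q_\infty$ has been studied since Imai's finiteness theorem \cite{Ima75}, and Chou, Daniels, Krijan and Najman determined it for curves defined over $\Q$ \cite{CDKN21}; see also \cite{Avc25, XY26}. We know of no published bound which applies to all curves over $\Q_\infty$.

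Our starting point is Thorne's proof that elliptic curves over $\Q_\infty$ are modular \cite{Tho19}. He reduces this to showing that two modular curves of genus one gain no points over $\Q_\infty$, which he does by Iwasawa theory. Here we need the same conclusion for infinitely many curves, with one prime $p$ serving for all of them.

A point which first appears in the $n$th layer is $p$-adically close to its conjugates. Using Kato's theorem \cite{Kat04}, and the methods of Mazur \cite{Maz78} and Chabauty--Coleman \cite{Col85}, we rule it out given a newform of level $N$ whose twisted $L$-values in that layer do not vanish. When $N$ is small compared with $p$, we find this form by Iwasawa theory. When $N$ is large, we use Rohrlich's method of averaging over Galois conjugates \cite{Roh84}. The main difficulty is that the coefficient field of a newform may meet $\Q(\mu_p)$, leaving few conjugates to average over. For $N\le p^{1-\delta}$ we avoid this by discarding a set of primes $p$ of density zero. For $N$ close to $p$ we use the slopes of $U_N$ and a large prime factor of $p-1$. (Counting exceptional primes, and appealing to large factors of shifted primes, is in the spirit of \cite{AHB85}.)

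We expect Theorem \ref{thm_main} to hold for all large $p$. We do not prove this: our density is small, and we exhibit no particular prime. The positivity of the density relies on the recent preprint \cite{OAI26}, which is used nowhere else. In particular, Theorem \ref{thm_precise} below is independent of it.

\section{The proof}

We will prove the following statement.
\begin{theorem}\label{thm_precise}
Let $\delta>0$ be sufficiently small. For all primes $p$ outside a set of density zero, if some elliptic curve $E$ over $\Q_\infty$ has torsion subgroup outside the list of Theorem \ref{thm_main}, then:
\begin{enumerate}
\item $E(\Q_\infty)$ has a point of prime order $N$, where $p^{1-\delta}<N\le(1+\sqrt p)^2$.
\item $p-1$ has no prime factor greater than $p^{1-\delta}$.
\end{enumerate}
\end{theorem}
By \cite[Theorem 1.1]{OAI26}, for $0<\delta<1/2$ the primes $p$ such that $p-1$ has a prime factor greater than $p^{1-\delta}$ have density $-\log(1-\delta)$. Thus Theorem \ref{thm_precise} implies Theorem \ref{thm_main}.

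From now on $P$ is large and $p\in[P,2P]$ is prime. `Almost all $p$' means all but $o(P/\log P)$ of these primes. Implied constants may depend on an arbitrarily small $\eps>0$. Let $\Q_n\subset\Q_\infty$ be the subfield of degree $p^n$, with Galois group $\Gamma_n$. For $n\ge1$ we put $q=p^{n+1}$, let $\sigma$ generate $\Gal(\Q_n/\Q_{n-1})$, and let $\cX_n$ be the set of Dirichlet characters of conductor $q$ and order $p^n$.

All newforms have weight 2. A newform $f$ has coefficients $a_m=\lambda_f(m)\sqrt m$, character $\psi$, coefficient field $K_f$ and abelian variety $A_f$. For a prime $N$, let $\cF_N$ be the set of newforms on $\Gamma_1(N)$. We call $f$ \emph{$n$-regular} if $L(f,\chi,1)\ne0$ for all $\chi\in\cX_n$. The vanishing of $L(f,\chi,1)$ is preserved by simultaneous Galois conjugation of $f$ and $\chi$ \cite{Shi77}. If $K_f\cap\Q(\mu_{p^n})=\Q$, it is therefore enough to test a single $\chi$.

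The field $\Q_\infty$ is totally real. A curve $E$ as in Theorem \ref{thm_precise} therefore gives a non-cuspidal point on $X_1(N)$ for a prime $N\ge11$, $N\neq13$, or on one of
\begin{equation}\label{eq_list}
\begin{gathered}
X_1(2,10),\quad X_1(2,12),\\ X_1(M)\quad (M=13,14,15,16,18,20,21,24,25,27,35,49).
\end{gathered}
\end{equation}
By Mazur's theorem this point is not rational. It is thus \emph{new in layer $n$} for some $n\ge1$, by which we mean non-cuspidal and defined over $\Q_n$ but not over $\Q_{n-1}$.

We first explain how $L$-values exclude new points. Fix an embedding $\overline\Q\subset\overline\Q_p$. Integrals are defined using the $p$-adic logarithm of the Jacobian. Within an open disc they are given by formal antiderivatives, also in the case of bad reduction \cite[\S3]{KRZB16}.

\begin{theorem}[Kato]\label{thm_kato}
Let $X$ be a curve over $\Q$ with a rational point $x_0$, whose Jacobian has $A_f$ as a quotient, and let $x\in X(\Q_n)$.
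\begin{enumerate}
\item If $f$ is $n$-regular, then $\int_x^{\sigma x}\omega=0$ for all differentials $\omega$ coming from $A_f$.
\item If $L(f,\chi,1)\neq0$ for some $\chi\in\cX_n$, then there are $\chi'\in\cX_n$ and a $K_f$-eigenvector $\omega\neq0$ coming from $A_f$ with $\sum_{g\in\Gamma_n}\chi'(g)\int_{x_0}^{gx}\omega=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Decompose the Weil restriction of $A_f$ from $\Q_n$ to $\Q$ according to the simple factors of $K_f[\Gamma_n]$. The pieces on which $\Gamma_n$ acts faithfully are isogenous to powers of the varieties $A_{f\otimes\chi}$, $\chi\in\cX_n$. By \cite[Corollary 14.3]{Kat04}, $A_{f\otimes\chi}(\Q)$ is finite if $L(f,\chi,1)\ne0$. Now apply the logarithm.
\end{proof}

Let $K/\Q_p$ be a finite extension with ramification index $e\le6$. Put $L=K\Q_n$ and $L'=K\Q_{n-1}$, and let $v$ be the normalized valuation of $L$. The ramification break of $L/L'$ is $s=e(p^n-1)/(p-1)$, so $v(p)=(p-1)s+e$. If $u\in L$ and $p\nmid v(u)$, then $v(\sigma u/u-1)=s$. Hence $v((\sigma u/u)^p-1)=ps$, and each further $p$th power adds $v(p)$. We obtain
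\begin{equation}\label{eq_val}
v\Big(\frac{\sigma u^m-u^m}{m}\Big)=\begin{cases} mv(u)+s&\text{if } p\nmid m,\\ mv(u)+s-e&\text{if } p\mid m,\end{cases}
\end{equation}
where for $m=0$ the quotient means $\log(\sigma u/u)$.

\begin{lemma}\label{lem_disc}
Let $D$ be the open unit disc over $L'$, and let $\omega$ be a bounded differential on $D$, defined over $L'$, with $k\le p-8$ zeros. If $x\in D(L)-D(L')$, then $\int_x^{\sigma x}\omega\ne0$.
\end{lemma}
\begin{proof}
Centre the coordinate $u$ at a point of $D(L')$ nearest to $x$. Then $j=v(u(x))$ is positive and prime to $p$. After scaling, $\omega=\sum_{m\ge1}b_mu^m\,du/u$, where the $b_m\in L'$ are integral and $b_{k+1}$ is a unit. Apply (\ref{eq_val}) to each term of the integral. The non-zero terms with $m<p$ have valuations which are distinct modulo $p$, and the least is at most $(k+1)j+s$. The other terms have valuation at least $pj+s-e$, which is larger.
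\end{proof}

Let $\kappa$ be the Teichm\"uller character modulo $p$, and put $I_p=[(\sqrt p-1)^2,(\sqrt p+1)^2]$.

\begin{proposition}\label{prop_local}
Let $N\geq 11$ be prime. In each of the following cases, $X$ has no new point in layer $n$.
\begin{enumerate}
\item $X$ is one of the curves (\ref{eq_list}), or $X=X_1(N)$ with $N\ne p$ and $N\le(1+\sqrt p)^2$; and its Jacobian has a quotient $A_f$ with $f$ $n$-regular.
\item $X=X_1(p)$, and some $n$-regular $f\in\cF_p$ has character $\kappa^a$ with $0.45p\le a\le0.55p$.
\item $X=X_1(N)$, $N$ divides no integer in $I_p$, and $L(f,\chi,1)\ne0$ for some $f\in\cF_N$ and $\chi\in\cX_n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $x$ is a new point.

(1) The field $K=\Q_p(\psi)$ is unramified. Choose $\omega\ne0$ coming from $A_f$, defined over $K$, which is an eigenvector for the diamond operators. The curve $X$ has good reduction, and the residue disc of $x$ is defined over $\Q_p$. For the curves (\ref{eq_list}), $\omega$ has boundedly many zeros. On $X_1(N)$ it has at most $(N^2-1)/12$ zeros, and a residue disc has at least $(N-1)/6$ diamond translates, so contains at most $(N+1)/2$ zeros. Lemma \ref{lem_disc} now contradicts Theorem \ref{thm_kato}.

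(2) Let $X'$ be obtained from $X_1(p)$ by adding full level 3 structure with a fixed Weil pairing. The 3-torsion of an elliptic curve is tamely ramified, of index at most 6. We can therefore choose $K$ so that $x$ lifts to $x'\in X'(L)$, and we may enlarge $K$ by an unramified extension.

We recall the structure of $X'$ from \cite[V.2]{DR73} and \cite[Chapters 12--13]{KM85}. It has $2g-2=2(p-1)(p-3)$, and an action of $H=(\SL_2(\F_3)\times\F_p^\times)/\pm1$. It is the union of two ordinary affinoids and $p-1$ supersingular annuli joining them. Over $K(\mu_p)$, each affinoid reduces to the ordinary locus of the Igusa curve, for which $2g-2+(p-1)=(p-1)(p-3)$. The first affinoid has good reduction over $K$. The second has no $L$-points, since $p-1\nmid v(p)$. Each annulus has a coordinate $y$ over $K$, with $0<v(y)<r=v(p)/(p-1)$, on which $\F_p^\times$ acts by $\kappa$.

Choose $\omega\ne0$ coming from $A_f$, defined over $\Q_p$, on which $\F_p^\times$ acts by $\kappa^a$. A maximal open disc in an affinoid or an annulus has stabilizer of order at most 3 in $H$, so contains at most $(p-3)/2$ zeros of $\omega$. Lemma \ref{lem_disc} thus applies, unless $x'$ lies in an annulus and $p\nmid v(y(x'))$.

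In this remaining case, write $\omega=\sum b_my^m\,dy/y$ on each annulus, where $m=a+t(p-1)$, $t\in\Z$. The concave function $z\mapsto\min_m(v(b_m)+mz)$ on $[0,r]$ has initial and final slopes $m_+\ge m_-$; write $m_\pm=a+t_\pm(p-1)$. The normalized reductions of $\omega$ on the two Igusa curves are regular on the ordinary locus, and have orders $m_+-1$ and $-m_--1$ at the supersingular points. Summing over the annuli, we find that both $\sum m_+$ and $-\sum m_-$ are at most $(p-1)(p-3)$. That is,
\[ \sum t_+\le p-3-a,\qquad -\sum t_-\le p-3+a. \]
The mean slope on $[0,r]$ is the same for every annulus, since it compares the norms of $\omega$ on the two affinoids. It therefore has absolute value at most $p-3$, and so $t_+\ge-1$ and $t_-\le0$ for every annulus. Each annulus has at least 4 translates under $H$. It follows that
\[ t_+\le(2p-a)/4<0.39p,\qquad t_-\ge-(p+a)/4>-0.39p. \]
The exponents $m$ with $a-p<t<a$ are distinct and non-zero modulo $p$. Exactly one of them minimizes $v(b_my(x')^m)$. Any other exponent has $t\geq t_++0.06p$ or $t\le t_--0.06p$. Since $v(y(x'))$ and $r-v(y(x'))$ are at least $1/(p-1)$, its valuation exceeds the minimum by at least $0.06p>e$. By (\ref{eq_val}) we get $\int_{x'}^{\sigma x'}\omega\neq0$, a contradiction.

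(3) Take $K=\Q_p$, so that $L$ has residue field $\F_p$. By the hypothesis on $N$, the elliptic curve has split multiplicative reduction and its point of order $N$ lies outside the identity component. Dividing by this point identifies $X_1(N)$ with the curve classifying embeddings of $\mu_N$. After a diamond operator, $x$ becomes a Tate curve with its standard $\mu_N$ and parameter $t\in L-L'$. Theorem \ref{thm_kato}(2) then gives
\[ \sum_{m\ge1}b_mR(t^m/m)=0,\qquad R=\sum_{g\in\Gamma_n}\chi'(g)g, \]
where the $b_m$ are the coefficients of a newform. They are integral, and $b_1=1$.

The space $(\sigma-1)L$ is one-dimensional over $\Q_p(\mu_{p^n})$, viewed as a quotient of $\Q_p[\Gamma_n]$, and $R$ is linear and injective on it. So if $y,z\in L$ and $|R(y)|\ge|R(z)|$, then $(\sigma-1)z\in\Z_p[\Gamma_n](\sigma-1)y$, and hence $v(\sigma z-z)\ge v(\sigma y-y)$. Now $d=\sigma t-t\neq0$ has valuation at least $s+1>v(p)/(p-1)$. For $m\ge2$, every term of
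\[ \frac{\sigma t^m-t^m}{m}=\sum_{j=1}^m\binom{m-1}{j-1}t^{m-j}\frac{d^j}{j} \]
therefore has valuation greater than $v(d)$. Thus $|R(t^m/m)|<|R(t)|$ for all $m\geq2$, a contradiction.
\end{proof}

It remains to find the newforms. For small levels we use the following criterion, whose supersingular case is Kurihara's argument \cite{Kur02}. If $L(f,1)\ne0$ and $r\in\Q$, put
\[ [r]=\frac{\pi}{L(f,1)}\int_0^\infty\big(f(r+iy)+f(-r+iy)\big)\,dy. \]
These symbols lie in $K_f$ and have bounded denominators, and $[0]=1$.

\begin{lemma}\label{lem_unit}
Suppose that $p$ does not divide the level of $f$. Let $\fp\mid p$ be an unramified prime of $K_f$ at which all $[r]$ are integral, and put $\zeta=\psi(p)$. Suppose that $\fp\nmid(a_p-1)(a_p-\zeta)$, and that $\fp$ does not divide both $a_p$ and $1+\zeta$. Then $f$ is $n$-regular for all $n\geq1$.
\end{lemma}
\begin{proof}
Let $\theta_n=\sum_{a\in(\Z/q\Z)^\times}[a/q]\sigma_a$ be the Mazur--Tate element in the group ring of $\Gamma_n$, for $n\ge0$. For $\chi\in\cX_n$, $\chi(\theta_n)$ is a non-zero multiple of $L(f,\overline\chi,1)$. View $\theta_n$ as a polynomial in $T$, where $1+T$ generates $\Gamma_n$. The Hecke relation $a_p[r]=\sum_{j \bmod p}[(r+j)/p]+\zeta[pr]$ gives $\theta_0=a_p-1-\zeta$ and
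\begin{align*}
\theta_1&\equiv(a_p-1)(a_p-\zeta)&&\bmod(\fp,T),\\
\theta_{n+1}&\equiv a_p\theta_n-\zeta T^{p^n-p^{n-1}}\theta_{n-1}&&\bmod(\fp,T^{p^n})\quad(n\ge1).
\end{align*}
If $\fp\nmid a_p$, then $\theta_n$ is a unit for $n\ge1$. If $\fp\mid a_p$, then $\theta_0$ and $\theta_1$ are units, and by induction $\theta_n\bmod\fp$ has $T$-adic order less than $p^{n-1}$ for $n\ge1$. In neither case is $\theta_n$ divisible by $\Phi_{p^n}(1+T)$, which is irreducible over $K_{f,\fp}$.
\end{proof}

To apply this uniformly in $N$, let $\cM=H_1(X_0(N),\text{cusps};\Z)$, let $\T$ be the Hecke algebra acting on $\cM$, and let $\mathbf e=\{0,\infty\}$. The ring $\T$ is reduced, since $N$ is prime.

\begin{lemma}\label{lem_hadamard}
There is an absolute constant $C$ such that:
\begin{enumerate}
\item A torsion-free quotient of $\T$ of rank $r$ has discriminant at most $N^{Cr}$.
\item If $w\in\cM$ is a sum of at most $B\ge N$ Manin symbols and $\T w$ has rank $r$, then $\T w$ has index at most $B^{Cr}$ in its saturation.
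\item For $f\in\cF_N$, there are at most $C$ primes $p\ge N$ with $K_f\cap\Q(\mu_{p^\infty})\neq\Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Sturm's bound, the $T_m$ with $m\le N$ span $\T\otimes\Q$. Their eigenvalues are at most $N^2$ in absolute value, so (1) follows from Hadamard's inequality. Each of these $T_m$ sends a Manin symbol to a sum of $N^{O(1)}$ Manin symbols. Moreover $\cM$ has coordinates in which every Manin symbol has entries $0,\pm1$: intersect with a basis of simple cycles in the dual graph of the Farey tessellation. So (2) follows in the same way. Likewise $K_f$ is spanned by the $a_m$ with $m\le N^2$, so has root discriminant $N^{O(1)}$. Each prime in (3) contributes a factor of at least $\sqrt p$ to it.
\end{proof}

\begin{proposition}\label{prop_small}
Fix $\eps>0$. The following hold for almost all $p$.
\begin{enumerate}
\item The Jacobian of each curve (\ref{eq_list}) has a quotient $A_f$ with $f$ $n$-regular for all $n$.
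\item For each prime $N\neq13$ with $11\le N\le P^{1/2-\eps}$, some $f\in\cF_N$ is $n$-regular for all $n$.
\item For each prime $N$ with $17\le N\le P^{0.58}$, some $f\in\cF_N$ is $1$-regular.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By the tables \cite{LMF}, we can choose $f$ with $L(f,1)\neq0$ such that either $\psi$ has odd order, or $K_f$ is imaginary quadratic and $f$ does not have CM. (For $M=13,16,18,25$ take 13.2.e.a, 16.2.e.a, 18.2.c.a, 25.2.d.a. Otherwise take an elliptic curve of conductor 20, 24 or $M$.) For large $p$, all $\fp\mid p$ are unramified and all symbols are $\fp$-integral.

If every $\fp\mid p$ divides $(a_p-1)(a_p-\zeta)$, then this number equals $pu$, where $u$ is an integer of $K_f$ with bounded conjugates. There are finitely many such $u$. For $u\ne0$ the possible $p$ lie in a thin set, so number $O(\sqrt P)$ \cite[\S\S9.4, 9.7]{Ser97}. For $u=0$ we have $a_p\in\{1,\zeta\}$, and such primes have density zero \cite{Ser81}. If some $\fp$ divides $a_p$ and $1+\zeta$, then $\zeta=-1$. In this case $a_p$ is a purely imaginary quadratic integer, so $p\mid a_p$ and $a_p=0$. Such primes also have density zero, as $f$ does not have CM \cite{Ser81}. Lemma \ref{lem_unit} applies to the remaining $p$.

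(2) By \cite[II.18]{Maz77}, there is a newform $f_0$ on $\Gamma_0(N)$ with $L(f_0,1)\ne0$ which is Eisenstein modulo a prime dividing $N-1$. In particular $a_p(f_0)\ne1$ whenever $p>N$. Suppose that $p$ divides neither $\disc\T$ nor the index of $\T\mathbf e$ in its saturation. Then $\T\otimes\Z_p$ is a product of unramified valuation rings, and $\mathbf e$ generates the plus part of each component of $\cM\otimes\Z_p$ belonging to $f_0$. The symbols $[r]$ are therefore $p$-integral. The non-zero integer $a_p-1$ is too small to be divisible by $p$, so Lemma \ref{lem_unit} applies at some $\fp$. By Lemma \ref{lem_hadamard} we have excluded $O(N)$ primes $p$ for each $N$, so $O(P^{1-2\eps})$ in all.

(3) We first show that, for given $N$, only $O(\log P)$ primes $p$ satisfy
\begin{equation}\label{eq_div}
(T_p-1)^2\mathbf e\in p\cM.
\end{equation}
Consider elements $w=(T_{p_1}-1)\cdots(T_{p_k}-1)(T_2-3)\mathbf e$, with $p_j\in[P,2P]$, such that the rank $r$ of $\T w$ is at most $N/2^k$. They are cuspidal, and have non-zero $f_0$-component. Choose one with $k$ maximal; then $k\ll\log P$. Let $R=\T/\mathrm{Ann}(w)$, and let $D$ be the product of $\disc R$ and the index of $\T w$ in its saturation. Lemma \ref{lem_hadamard} gives $\log D\ll r\log^2P$.

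Let $p$ satisfy (\ref{eq_div}). By maximality, $r_1>r/2$ of the $r$ newforms belonging to $R$ have $a_p\neq1$. The product of their $a_p-1$ is a non-zero integer of size at most $(2\sqrt p+1)^{r_1}$. So at least $0.4r_1\geq r/5$ of them have $a_p\not\equiv1\bmod p\overline\Z_p$. Let $R_\fm$ be the local factor of $R\otimes\Z_p$ belonging to such a form. Either $R_\fm$ is not \'etale, or $T_p-1$ is a unit in it. In the first case, the nilradical of $R_\fm/p$ has at least half its dimension and lies in the kernel of the trace form. In the second case, $w\in p\cM_\fm$. Either way $R_\fm$ contributes at least half its rank to $\mathrm{ord}_pD$. Thus $\mathrm{ord}_pD\ge r/10$, and the claim follows.

Now suppose that $L(f,\chi,1)=0$ for all $f$ on $\Gamma_0(N)$ and all $\chi\in\cX_1$. Then the $p$ coefficients of $\sum_a\{a/p^2,\infty\}\sigma_a\in\cM[\Gamma_1]$ are equal. Their sum is $((T_p-1)^2-p)\mathbf e$, so (\ref{eq_div}) holds. For almost all $p$, each $N$ therefore has a non-vanishing pair $(f,\chi)$.

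Finally we discard those $p$ for which some $f$ on some $\Gamma_0(N)$ has $F=K_f\cap\Q(\mu_p)$ of degree $d>1$. For such an $f$, the trace $\alpha$ of $a_m$ to $F$ is irrational for some $m\le N$. In the basis of primitive $p$th roots of unity, the coefficients of $\alpha$ take two different integer values, each at least $(p-1)/d$ times. By Parseval's identity, some conjugate has $|\alpha|^2\ge p/2d$. Hence $[K_f:\Q]\gg P^{1/2}N^{-1/2-\eps}$. There are $O(N^{3/2+\eps}P^{-1/2})$ such Galois orbits of level $N$, and each accounts for $O(1)$ primes $p$. In all we discard $O(P^{0.96})$ primes.
\end{proof}

For larger levels we argue analytically. Put $\e(z)=\exp(2\pi iz)$, and let $G\subset(\Z/q\Z)^\times$ be the subgroup of order $p-1$. Bourgain's theorem on exponential sums over subgroups \cite{Bou05} provides an absolute constant $0<\eta<1/10$ such that
\begin{equation}\label{eq_bourgain}
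\sum_{g\in G}\e(ag/q)\ll p^{1-\eta}\qquad(n\le200,\ q\nmid a).
\end{equation}
For $h\mid p-1$, a \emph{class of index $h$} is an orbit $\cC\subset\cX_n$ of the subgroup of index $h$ in $\Gal(\Q(\mu_{p^n})/\Q)$. Given $\cC$ and a character $\xi$ modulo $p$, we put
\[ \gamma(b)=\frac1{|\cC|}\sum_{\chi\in\cC}\chi(b),\qquad \rho(b)=\frac1{|\cC|}\sum_{\chi\in\cC}\frac{\tau(\chi)\tau(\chi\xi)}{q}\,\overline\chi(b), \]
where $\tau$ denotes the Gauss sum. These are functions on $(\Z/q\Z)^\times/G$, and each has squared $\ell^2$-norm $p^n/|\cC|\le2h$. Let $r(x)$ be the greatest number of positive integers $m\le x$ lying in one coset of $G$.

\begin{lemma}\label{lem_sums}
\begin{enumerate}
\item We have $r(x)\ll xp^{-n}+q^\eps\min(x^{2/3},p)$. If $n\le200$, the last $p$ may be replaced by $p^{1-\eta}$.
\item We have $\rho(b)\ll hpq^{-1/2}$ and $\rho(b)\ll hq^{-\eta/4}$.
\end{enumerate}
\end{lemma}
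\begin{proof}
(1) Clearly $r(x)\le p(1+x/q)$. The refinement for $n\le200$ follows from (\ref{eq_bourgain}) and the Erd\H os--Tur\'an inequality. It remains to show $r(x)\ll q^\eps x^{2/3}$ for $q^\eps<x\le q$. As in \cite{BKS08}, products of $k$ elements of a coset lie in one coset, so the divisor bound gives $r(x)^k\ll_k x^\eps p(1+x^k/q)$. Recall that $p\le q^{1/2}$. If $x\le q^{1/3}$, take $k$ maximal with $x^k\le q$. If $q^{1/3}<x\le q^{1/2}$, take $k=3$. If $x>q^{1/2}$, multiply the bounds for $k=1$ and $k=2$.

(2) Write $\chi(1+p^nt)=\e(-a_\chi t/p)$. Then $\cC$ consists of the $\chi$ with $a_\chi$ in some coset $A$ of a subgroup of $\F_p^\times$. For any $\chi$ trivial on $G$, the sum of $\chi(u)\e(u/q)$ over $u$ reducing into $A$ is $\tau(\chi)$ if $\chi\in\cC$, and 0 otherwise. By orthogonality,
\[ \rho(b)=\frac{p^n}{q|\cC|}\sum_{g\in G}\ \sum_{\substack{u\bmod q\\ u\bmod p\,\in A}}\xi(gb\overline u)\,\e\Big(\frac{u+gb\overline u}q\Big). \]
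We may take $b=z^2$ with $z\equiv1\bmod p$. Stationary phase \cite[\S12.3]{IK04} gives
\[ |\rho(z^2)|\le2hq^{-1/2}\Big|\sum_{g\in G}1_A(g)\xi(g)\Big(\frac gq\Big)\e(2gz/q)\Big|. \]
This proves the first bound, which implies the second when $n\ge2$. If $n=1$, expand $1_A$ in characters. For any character $\xi'$ of $G$, (\ref{eq_bourgain}) gives
\[ \Big|\sum_g\xi'(g)\e(2gz/q)\Big|^2\le\sum_{g'\in G}\Big|\sum_g\e(2(g'-1)gz/q)\Big|\ll p^{2-\eta}.\qedhere \]
\end{proof}

For $f\in\cF_N$, put $w_f=1/4\pi\|f\|^2$, where $\|f\|^2$ is the integral of $|f|^2$ over $X_1(N)$. We have $N^{-2-\eps}\ll w_f\ll N^{-2+\eps}$ \cite{HL94}. We write $m\sim x$ for $x\le m<2x$, and put $\Delta(x)=1+(x/N)^{1/2}+x/N^2$. The second part of the next lemma is a simple form of the large sieve of Iwaniec and Li \cite{IL07}.

\begin{lemma}\label{lem_sieve}
\begin{enumerate}
\item We have $\sum_fw_f\lambda_f(m)=1_{m=1}+O(m^{1/4+\eps}N^{-3/2})$.
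\item If $\sum|\alpha_m|^2\le1$, then $\sum_fw_f|\sum_{m\sim x}\alpha_m\lambda_f(m)|^2\ll\Delta(x)$. If the $\alpha_m$ may depend on the character of $f$, this holds with $1+x/N$ in place of $\Delta(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Average Petersson's formula over the even characters modulo $N$. The error term is $-2\pi\sum_{N\mid c}c^{-1}S_cJ_1(4\pi\sqrt m/c)$, where $S_c$ is the Kloosterman sum $S(m,1;c)$ restricted to residues $\equiv\pm1\bmod N$. Weil's bound and stationary phase give $S_c\ll c^{1/2+\eps}$, with an extra factor $N^{-1/2}$ if $N^2\nmid c$. Now use $J_1(z)\ll\min(z,z^{-1/2})$.

(2) By duality, we must show that $\sum_{m\sim x}|a_m(F)|^2/m\ll\Delta(x)\|F\|^2$ for every cusp form $F$. Up to a constant, the left side is at most the integral of $|F|^2$ over the region $0\le\Re z<1$, $\Im z\ge1/x$. Consider a point of $X_1(N)$ lying over a point $z'$ of the standard fundamental domain, and put $y=\Im z'$. Its preimages in the region correspond to pairs $(c,d)$, in a fixed class modulo $N$, with $|cz'+d|^2\le xy$. Their number is
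\[ \ll\big(1+\sqrt{x/y}/N\big)\big(1+\sqrt{xy}/N\big)\ll1+\sqrt{xy}/N+x/N^2. \]
The cusps have width at most $N$, so Parseval's identity at each cusp gives $\int\sqrt y\,|F|^2\ll\sqrt N\|F\|^2$. This proves the first bound. For the second, treat each character separately on $\Gamma_0(N)$. There one counts primitive vectors of the lattice $\Z Nz+\Z$ in a disc of area $\pi x\Im z$, and there are $O(1+x/N)$ of them.
\end{proof}

\begin{proposition}\label{prop_large}
Let $N$ be a prime with $p\le N^{2+\eta}$, and let $n\ge1$.
\begin{enumerate}
\item Suppose that $N\ne p$, and that $p\le N^{7/4}$ if $n=1$. Then $\gg N^{2-\eps}\min(1,N^{3/2}/p)$ forms $f\in\cF_N$ have $L(f,\chi,1)\ne0$ for some $\chi\in\cX_n$.
\item Suppose that $p^{0.99}\le N\le2p$, and let $h\mid p-1$. For all but $O(h^3p^{2-\eta/100})$ forms $f\in\cF_N$, every class of index $h$ contains a $\chi$ with $L(f,\chi,1)\ne0$.
\end{enumerate}
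The constants do not depend on $n$.
\end{proposition}
\begin{proof}
The approximate functional equation reads
\begin{equation}\label{eq_afe}
L(f,\chi,1)=\sum_m\frac{\lambda_f(m)\chi(m)}{\sqrt m}\exp\Big({-\frac{2\pi m}X}\Big)+\epsilon(f,\chi)\sum_m\frac{\overline{\lambda_f(m)\chi(m)}}{\sqrt m}\exp\Big({-\frac{2\pi m}Y}\Big).
\end{equation}
If $N\ne p$, then $XY=Nq^2$ and $\epsilon(f,\chi)=\epsilon_f\chi(N)\tau(\chi)^2/q$. If $N=p$, then $XY=q^2$ and $\epsilon(f,\chi)=\epsilon_f\tau(\chi)\tau(\chi\psi)/q$. In both cases $\epsilon_f$ has absolute value 1 and is independent of $\chi\in\cX_n$. Averaging over a class $\cC$ thus introduces $\gamma$ in the first sum, and a translate of $\rho$ in the second.

Like Chinta \cite{Chi02}, we also use a mollifier. Let $\mu_f$ be the Dirichlet inverse of $\lambda_f$, and let $B_f$ be the average over $\cC$ of $L(f,\chi,1)\sum_{k\le Z}\mu_f(k)\chi(k)k^{-1/2}$. Then
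\[ B_f=1+O(Z^2/X)+B_f'+B_f'', \]
where $B_f'$ comes from the terms of the first sum with $mk>Z$, and $B''_f$ from the second sum.

Suppose first that $q\ge N^{100}$, so that $h\le p\le q^{0.021}$. Take $Y=q^{1/2}$ and $Z=q^{1/10}$. The function $\gamma$ is supported on at most $p^2$ residue classes modulo $q$. Trivial estimates and Lemma \ref{lem_sums}(2) give
\[ B'_f\ll q^\eps p^2\big(Z^{-1/2}+\sqrt{XZ}/q\big),\qquad B''_f\ll q^\eps p^2\sqrt{YZ/q}. \]
Both are $o(1)$. So $B_f\neq0$ for every $f$ and $\cC$, and both assertions hold.

We now assume $q<N^{100}$. Then Lemma \ref{lem_sums}(1) gives $r(x)\ll xp^{-n}+N^\eps\min(x^{2/3},N^{2-\eta})$. Let $\phi$ be a translate of $\gamma$ or $\rho$, and let $\alpha_m\ll N^\eps$, both being independent of $f$. By Lemma \ref{lem_sieve}(2),
\begin{equation}\label{eq_mean}
\sum_fw_f\Big|\sum_{m\sim x}\frac{\alpha_m\phi(m)\lambda_f(m)}{\sqrt m}\Big|^2\ll hN^\eps\frac{\Delta(x)r(2x)}x\ll hN^{2\eps}\Big(x^{-1/3}+N^{-\eta/4}+\frac{\Delta(x)}{p^n}\Big).
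\end{equation}
When $\phi$ is a translate of $\rho$ and $x\le N$, we use instead the bound $h^2N^\eps q^{-\eta/2}$, which follows from Lemma \ref{lem_sums}(2). The sums in (\ref{eq_afe}) may be cut off at $XN^\eps$ and $YN^\eps$, and split into dyadic ranges.

(1) Take $h=1$, and let $V_f$ be the average of $L(f,\chi,1)$ over $\cX_n$. Choose $X=p^{4n/3}N^{1.99}$, so that $Y=p^{2+2n/3}N^{-0.99}$. Here $\gamma$ has $\ell^1$-norm 2. By Lemmas \ref{lem_sums}(1) and \ref{lem_sieve}(1), the first sum contributes
\[ 1+O\big(N^{\eps-3/2}(X^{3/4}p^{-n}+p^{5/8})\big)=1+o(1) \]
to $\sum w_fV_f$. If $q<N^{1/2}$, then $Y<N^{-0.3}$ and the second sum is negligible. Otherwise our hypotheses give
\[ \Delta(Y)p^{-n}=p^{-n}+p^{1-2n/3}N^{-0.995}+p^{2-n/3}N^{-2.99}\ll N^{-0.07}, \]
so the second sum has mean square $o(1)$. Thus $\sum w_fV_f=1+o(1)$. On the other hand, the choice $X=Y=q\sqrt N$ and (\ref{eq_mean}) give $\sum w_f|V_f|^2\ll N^\eps(1+pN^{-3/2})$. The Cauchy--Schwarz inequality proves (1).

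(2) Take $X=q\sqrt N$ and $Z=p^{\eta/10}$, so that $\Delta(XZ)p^{-n}\ll p^{-0.2}$. The Hecke relations give
\[ B'_f=\sum_{d\le Z}\frac{\psi(d)}d\sum_{a:\ ad^2>Z}\frac{\beta(a,d)\gamma(ad^2)\lambda_f(a)}{\sqrt a}, \]
where $\beta(a,d)\ll N^\eps$ is independent of $f$ and supported on $a\le XZN^\eps$. Apply Cauchy--Schwarz to the sum over $d$, with weights $1/d$. The terms with $a>Z^{1/3}$ are bounded by (\ref{eq_mean}). For the other terms, apply Lemma \ref{lem_sieve}(2) and then sum over $d>Z^{1/3}$ using Lemma \ref{lem_sums}(1). This is allowed because $(\Z/q\Z)^\times/G$ has odd order, so $d\mapsto\gamma(ad^2)$ has the same norm as $\gamma$. We obtain
\[ \sum_fw_f|B'_f|^2\ll hp^\eps Z^{-1/9}. \]
For $B''_f$ we treat each $k\le Z$ separately, which costs a factor $Zp^\eps$ in the mean square. If $N\neq p$, the bounds above give
\[ \sum_fw_f|B''_f|^2\ll h^2Zp^{\eps-\eta/5}. \]
If $N=p$, then $\rho$ depends on $\psi$, so we use the second bound of Lemma \ref{lem_sieve}(2). The ranges $x\le p$ are treated as before. Since now $Y=qp^{-1/2}$, the other ranges contribute $\ll hp^{\eps-1}r(Yp^\eps)\ll hp^{3\eps-\eta}$, and the same estimate holds. It follows that $B_f=0$ for only $O(h^2p^{2-\eta/100})$ forms $f$. There are $h$ classes, so this proves (2).
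\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_precise}]
Let $0<\delta\le\eta/1000$. By Propositions \ref{prop_local}(1) and \ref{prop_small}, for almost all $p$ there are no new points on the curves (\ref{eq_list}), or on $X_1(N)$ with $11\le N\le P^{1/2-\eta/8}$. There are also no new points in layer 1 when $N\le P^{0.58}$. In all remaining cases we have $p\le N^{2+\eta}$, and $p\le N^{7/4}$ if $n=1$.

Suppose next that $P^{1/2-\eta/8}<N\le p^{1-\delta}$. Call $p$ bad for $N$ if the number of $f\in\cF_N$ with $K_f\cap\Q(\mu_{p^\infty})\ne\Q$ reaches the lower bound of Proposition \ref{prop_large}(1). By Lemma \ref{lem_hadamard}(3), only $O(N^\eps(1+PN^{-3/2}))$ primes are bad for $N$. Summing over $N\le(2P)^{1-\delta}$, we see that almost all $p$ are bad for no $N$. For these $p$ there is an $n$-regular form in each remaining case, and Proposition \ref{prop_local}(1) applies.

If $N>p^{1-\delta}$ divides no integer in $I_p$, then Propositions \ref{prop_large}(1) and \ref{prop_local}(3) exclude new points. This proves the first assertion.

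For the second, suppose that $p-1=h\ell$, where $\ell>p^{1-\delta}$ is prime. Let $F$ be the subfield of $\Q(\mu_p)$ of degree $\ell$. It remains to consider primes $N>p^{1-\delta}$ which divide an integer in $I_p$. We claim that, for all such $p$ but $o(P/\log P)$, and all such $N$,
\begin{equation}\label{eq_claim}
\#\{f\in\cF_N: F\not\subset K_f\}\gg p^{2-2\delta}.
\end{equation}
When $N=p$, we count only forms whose character is as in Proposition \ref{prop_local}(2).

Suppose that $N=p$. Take $\psi=\kappa^a$ with $12\mid a$ and $0.45p\le a\le0.55p$. The dimension formula gives $\dim S_2(p,\psi)=h\ell/12-c$ with $5/6\le c\le2$. If $F\subset K_f$, then $\ell$ divides $[K_f:\Q(\psi)]$. The number of such $f$ with character $\psi$ is therefore a multiple of $\ell$, and at least $\ell/12-2$ forms remain. Summing over $a$ gives (\ref{eq_claim}).

Suppose that $N\ne p$. Write $kN=p+b$, with $k\le2p^\delta$ and $|b|\le1+2\sqrt p$. If $N$ splits in $F$, then $p$ divides $b^h-k^h$. This integer is non-zero, because $N\not\equiv\pm1\bmod p$, and it has $O(h)$ prime factors in $[P,2P]$. After discarding $O(P^{1/2+3\delta})$ primes $p$, we may thus assume that $N$ is inert in $F$.

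Fix a prime of $\Q(\mu_{N-1})$ above $N$, with normalized valuation $v_N$ and Teichm\"uller character $\kappa_N$. For even $j$ with $0<j<N-1$, we have
\[ v_N\big(\det(U_N\mid S_2(N,\kappa_N^{-j}))\big)=j/12+O(1). \]
This is the equality of the endpoints of the Newton and Hodge polygons \cite{Ulm95}: the eigenvalues of $U_N$ are those of Frobenius on an eigenspace in the cohomology of the Igusa curve, and the relevant Hodge number is $\dim S_{j+2}(\SL_2(\Z))$. A Galois orbit with $F\subset K_f$ contributes to the determinant the norm of an integer of $F(\psi)$. Since $N$ is inert in $F$ and splits in $\Q(\psi)$, this norm has valuation a non-negative multiple of $\ell$. If $j\le\ell$, that valuation must be zero. Every eigenvalue $a_N$ has valuation at most 1, as $|a_N|^2=N$. So at least $j/12-O(1)$ forms with this character have $F\not\subset K_f$. Summing over $j\le\min(\ell,N-2)$ gives (\ref{eq_claim}).

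Finally, the degree of $K_f\cap\Q(\mu_{p^\infty})$ divides $[K_f:\Q(\psi)]<p$, so it divides $p-1$. For the forms counted in (\ref{eq_claim}) it divides $h$, and so the set of $\chi\in\cX_n$ with $L(f,\chi,1)=0$ is a union of classes of index $h$. By Proposition \ref{prop_large}(2), this set is empty for all but $O(p^{2+3\delta-\eta/100})=o(p^{2-2\delta})$ of these forms. Hence for every $n$ one of them is $n$-regular, and parts (1) and (2) of Proposition \ref{prop_local} show that $X_1(N)$ has no new points.
\end{proof}

\end{document}
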